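\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ds}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The isomorphism problem for modules]
{The isomorphism problem for modules over polynomial rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in characteristic zero, no algorithm decides whether two finitely generated modules over a polynomial ring are isomorphic, or whether a projective module over an affine domain is free. We also prove undecidability of conjugacy for polynomial matrices and polynomial automorphisms, and of homeomorphism for closed manifolds with free abelian fundamental group.
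\end{abstract}

\subjclass[2020]{Primary 13C10, 03D35; Secondary 19C20, 20F10}

\keywords{isomorphism problem, projective module, discriminant, Dennis--Stein symbol, conjugacy problem}

\maketitle

\section*{Introduction}

Let $k$ be a commutative domain of characteristic zero, such as $\Z$, $\Q$ or $\mathbb C$, and write $M_k$ for $M\otimes_\Z k$. A matrix $\Phi$ over $R=\Z[t_1,\dots,t_m]$ presents the $k[t_1,\dots,t_m]$-module $(\coker\Phi)_k$.

\begin{maintheorem}
\label{thm1}
\begin{enumerate}
\item[(1)] There are an integer $m$ and a matrix $\Phi_0$ over $R$ with the following property. No algorithm decides, given a matrix $\Phi$ over $R$ of the same size, whether $(\coker\Phi)_k\cong(\coker\Phi_0)_k$ as $k[t_1,\dots,t_m]$-modules.
\item[(2)] There is a finitely generated subring $C$ of a polynomial ring over $\Z$ with the following property. No algorithm decides, given an idempotent $\pi\in M_6(C)$ of rank three, whether $\pi C_k^6$ is a free $C_k$-module. The same holds for ``stably free''.
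\end{enumerate}
\end{maintheorem}

The objects constructed in this paper do not depend on $k$. Inputs always have integer coefficients, so $k$ need not be computable.

A basic question of computational commutative algebra is \emph{whether two presentations define isomorphic modules}. The Smith normal form answers it over $\Z$ and over $\Q[t]$. The algorithms of Grunewald and Segal \cite{GS} answer it for modules that are finitely generated as abelian groups. A special case is \emph{whether a given module is free}. Over $\Q[t_1,\dots,t_m]$ this is decidable by the Quillen--Suslin theorem, and Logar and Sturmfels \cite{LS} showed how to find a basis. Some neighboring problems are known to be undecidable, such as embeddability of varieties \cite{KC} and, recently, the existence of a trinomial in an ideal \cite{BHK}; see \cite{Po} for a survey. We know of no earlier answer to the first question for general $m$, or to the second for general affine algebras.

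Our argument resembles the one by which Ceken, Palmieri, Wang and Zhang classify a family of $(-1)$-quantum Weyl algebras \cite[Theorem 3 and Lemma 3.1]{CPWZ}. An isomorphism can change the discriminant only by a unit of a polynomial ring, hence only by a constant, and one concludes by comparing monomials. The units of a polynomial ring over a field form its group $K_1$. Determinants do not separate our modules, and our invariant lies in $K_2$ rather than $K_1$. It is a symbol, which an isomorphism can again change only by a constant [Lemma \ref{lem-disc}]. The modules are glued by the commutator of two opposite shears. These are the linear case of the shears that generate a free product in \cite[Section 2]{CPWZ}, and we work modulo an ideal where they commute.

Three ingredients are borrowed. Encoding Diophantine equations by Euler operators goes back to Adler \cite{Ad}; see also \cite{DL,AP}. The gluing is Milnor's \cite{Mi}, and the link between $K_2$ and one-forms is due to Bloch \cite{Bl} and to Maazen and Stienstra \cite{MS}. The main new step is to express an undecidable linear system of partial differential equations as the exactness of a one-form on a finitely generated ring.

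Our second result is about conjugacy. The conjugacy problem in $GL_n(\Z)$ is solvable by work of Grunewald and of Sarkisyan (see \cite{GS}), although Miller \cite{Ml} constructed finitely generated subgroups in which it is not. The groups $SL_n(\Z[t_1,\dots,t_m])$, $n\geq3$, are finitely generated by a theorem of Suslin \cite{Su}.

\begin{maintheorem}
\label{thm2}
There are integers $m$ and $n$ such that conjugacy is undecidable in each of the following groups, even when one of the two elements is fixed.
\begin{enumerate}
\item[(1)] $SL_n(k[t_1,\dots,t_m])$ and $GL_n(k[t_1,\dots,t_m])$.
\item[(2)] The automorphism group of the polynomial $k$-algebra in $m+n$ variables.
\end{enumerate}
\end{maintheorem}

Section \ref{sec3} gives an application to topology. Markov \cite{Mr} derived the undecidability of the homeomorphism problem from undecidable problems about the fundamental group. For simply connected closed manifolds of dimension at least five, Nabutovsky and Weinberger \cite{NW} proved that the problem is decidable. Their theorem does not extend to abelian fundamental groups.

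\begin{maintheorem}
\label{thm3}
There is a closed PL manifold $M_0$ with fundamental group $\Z^m$ for which no algorithm decides whether a given closed PL manifold, of the same dimension and with the same fundamental group, is homeomorphic to $M_0$. The same holds for homotopy equivalence.
\end{maintheorem}

Section \ref{sec4} contains examples and some questions that remain open.

\section{Proof of Theorem \ref{thm1}}
\label{sec1}

Every isomorphism that we construct is defined over $\Z$, and every one that we exclude is excluded over the fraction field of $k$. So from now on $k$ is a field of characteristic zero. Differentials of $k$-algebras are taken over $k$, and all others over $\Z$.

By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mt}, there is a polynomial $p=\sum_\alpha p_\alpha T^\alpha\in\Z[T_0,\dots,T_q]$ such that
\[
D:=\{e\in\N\mid p(e,n_1,\dots,n_q)=0\text{ for some }n_1,\dots,n_q\in\N\}
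\]
is not recursive. After multiplying $p$ by $T_0$, we may assume that $p$ has no constant term and that $0\in D$. Let $\theta_i=x_i\,\partial/\partial x_i$ and $\theta=(\theta_0,\dots,\theta_q)$.

\begin{lemma}
\label{lem-euler}
Consider the equations
\begin{equation}
\label{E1.1.1}\tag{E1.1.1}
p(\theta)v=0,\qquad v(x_0,1,\dots,1)=x_0^e.
\end{equation}
If $e\in D$, they have a solution in $\Z[x_0,\dots,x_q]$. If $e\notin D$, they have none in $k[x_0,\dots,x_q]$.
\end{lemma}

\begin{proof}
The operator $p(\theta)$ multiplies $x_0^{n_0}\cdots x_q^{n_q}$ by $p(n_0,\dots,n_q)$. So a zero of $p$ with $n_0=e$ gives a monomial solution. Conversely, every exponent vector occurring in a solution is a zero of $p$, and by the second equation one of them has $n_0=e$.
\end{proof}

Let $\mathcal X=\{x_0,\dots,x_q,y,z\}$ and $S=\Z[\mathcal X]$. For a submodule $K\subseteq S^l$, put $K\Omega=\bigoplus_{t\in\mathcal X}K\,dt\subseteq(\Omega^1_S)^l$ and
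\[
H:=(\Omega^1_S)^l\big/\big(d(S^l)+K\Omega\big).
\]
This is an abelian group, but in general not an $S$-module.

\begin{lemma}
\label{lem-system}
There are an integer $l$, a submodule $K\subseteq S^l$ and a vector $c\in S^l$ with $yc\in K$, such that the class of $\omega_e:=x_0^e\,c\,dy$ is zero in $H$ when $e\in D$, and is nonzero in $H_k$ when $e\notin D$.
\end{lemma}

\begin{proof}
Introduce unknowns $h_\alpha$ and $h_{\alpha,t}$, where $t\in\mathcal X$, $\alpha\in\N^{q+1}$ and $|\alpha|\leq\deg p$. Let $l$ be their number, and let $\varepsilon_0,\dots,\varepsilon_q$ be the unit vectors of $\N^{q+1}$. In the following system, a congruence of one-forms is a congruence of their coefficients:
\begin{align}
dh_\alpha+\textstyle\sum_{t}t\,dh_{\alpha,t}&=0
 &&\text{for all }\alpha,\label{E1.2.1}\tag{E1.2.1}\\
x_i\,dh_{\alpha,x_i}-z\,dh_{\alpha+\varepsilon_i,z}&\equiv0
 &&\text{mod }(y),\text{ for all }i\text{ and }|\alpha|<\deg p,\label{E1.2.2}\tag{E1.2.2}\\
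\textstyle\sum_\alpha p_\alpha\,dh_{\alpha,z}&\equiv0
 &&\text{mod }(y),\label{E1.2.3}\tag{E1.2.3}\\
dh_{0,z}&\equiv x_0^e\,dy
 &&\text{mod }(y,x_1-1,\dots,x_q-1).\label{E1.2.4}\tag{E1.2.4}
\end{align}
The left-hand sides are $S$-linear forms evaluated on the vector $dh$. Let $K$ consist of the vectors in $S^l$ on which each of these linear forms vanishes modulo the indicated ideal. Define $c$ by $c_{0,z}=1$ and $c_0=-z$, all other entries being zero. Since $p_0=0$, the last linear form takes the value $1$ on $c$ and the others take the value $0$. Hence $yc\in K$, and $h$ solves the system if and only if $dh-\omega_e\in K\Omega$. The same is true over $k$, which is flat over $\Z$.

Suppose that $e\in D$, and let $v$ be an integral solution of \eqref{E1.1.1}. Put
\[
V_\alpha=yz\,\theta^\alpha v,\qquad
h_{\alpha,t}=\partial V_\alpha/\partial t,\qquad
h_\alpha=V_\alpha-\textstyle\sum_t t\,h_{\alpha,t}.
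\]
Then \eqref{E1.2.1} holds. Modulo $y$, the other three left-hand sides are
\[
z(\theta_i\theta^\alpha v-\theta^{\alpha+\varepsilon_i}v)\,dy,\qquad
(p(\theta)v)\,dy,\qquad v\,dy.
\]
So $h$ solves the system.

Conversely, let $h\in S_k^l$ be a solution, and put $V_\alpha=h_\alpha+\sum_t t\,h_{\alpha,t}$. Equation \eqref{E1.2.1} says that $h_{\alpha,t}=\partial V_\alpha/\partial t$. Let $v_\alpha\in k[x_0,\dots,x_q]$ be the coefficient of $yz$ in $V_\alpha$. The coefficient of $y^0z^1\,dy$ in \eqref{E1.2.2} gives $\theta_iv_\alpha=v_{\alpha+\varepsilon_i}$, so that $v_\alpha=\theta^\alpha v_0$. The coefficients of $y^0z^0\,dy$ in \eqref{E1.2.3} and \eqref{E1.2.4} now show that $v_0$ solves \eqref{E1.1.1}. Thus $e\in D$.
\end{proof}

To realize $H$ by one-forms on a ring, we need nonzero nilpotent elements whose differentials vanish. This is a failure of the Poincar\'e lemma of the kind studied by Reiffen \cite{Re}. We use the polynomial $a^2b^2+a^5+b^5$, which serves the same purpose in an example of Gabber; see \cite{MuS}.

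Let $P=S[a_1,b_1,\dots,a_l,b_l]$, and let $\m$ be the ideal generated by all $a_j$ and $b_j$. Put
\[
F_j=a_j^2b_j^2+a_j^5+b_j^5,\qquad F(v)=\textstyle\sum_jv_jF_j\quad(v\in S^l).
\]
Let $I\subseteq\m$ be the ideal generated by
\[
\m^6,\qquad \m F_j,\quad \partial F_j/\partial a_j,\quad \partial F_j/\partial b_j\quad(1\leq j\leq l),\qquad F(v)\quad(v\in K).
\]
Set $A=P/I$ and $N=\m/I$. Then $A=S\oplus N$ and $N^6=0$.

\begin{lemma}
\label{lem-forms}
There is a $k$-linear map $\Lambda:\Omega^1_{A_k}/dA_k\to H_k$ that sends $F(v)\,dy$ to $v\,dy$ for every $v\in S^l$.
\end{lemma}

\begin{proof}
Define an $S$-linear map $\lambda=(\lambda_1,\dots,\lambda_l):P\to S^l$ by
\[
\lambda_j(a_j^2b_j^2)=5,\qquad\lambda_j(a_j^5)=\lambda_j(b_j^5)=-2,
\]
and by letting $\lambda_j$ vanish on all other monomials in the $a_i$ and $b_i$. Then $\lambda(F(v))=v$. The map $\lambda$ kills $\m^6$. It kills $\m F_j$, because no monomial in its support properly divides another. Next, $\partial F_j/\partial a_j=2a_jb_j^2+5a_j^4$. The only monomial in the $a_i,b_i$ whose product with this polynomial meets the support of $\lambda$ is $a_j$, and
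\[
\lambda_j(2a_j^2b_j^2+5a_j^5)=10-10=0.
\]
So $\lambda$ kills the ideal generated by $\partial F_j/\partial a_j$, and likewise the one generated by $\partial F_j/\partial b_j$. Therefore $\lambda(I)\subseteq K$.

Define $\Lambda:\Omega^1_P\to(\Omega^1_S)^l$ by $\Lambda(f\,dt)=\lambda(f)\,dt$ for $t\in\mathcal X$, and $\Lambda(f\,da_j)=\Lambda(f\,db_j)=0$. Since $\lambda$ commutes with $\partial/\partial t$, we have $\Lambda(df)=d\lambda(f)$. Also $\Lambda(I\Omega^1_P)\subseteq K\Omega$. The Leibniz rule gives $P\,dI\subseteq dP+I\Omega^1_P$, so
\[
\Omega^1_A/dA=\Omega^1_P/(dP+I\Omega^1_P).
\]
Thus $\Lambda$ induces a map $\Omega^1_A/dA\to H$, which we tensor with $k$.
\end{proof}

We now state the facts from $K$-theory that will be used. For a commutative ring $O$, let $E_n(O)$ be the group generated by the elementary matrices $E_{ij}(r)$, and let $\St_n(O)$ be the Steinberg group, with generators $x_{ij}(r)$. We omit $n$ for the stable groups. Then $K_1(O)=GL(O)/E(O)$, and $K_2(O)$ is the kernel of $\St(O)\to E(O)$.

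\begin{enumerate}
\item[(a)] If $O$ is a polynomial ring over $k$, then $K_1(O)=k^\times$ and $K_2(O)=K_2(k)$ \cite{BHS,Qu}.
\item[(b)] When $1-rs$ is a unit, the \emph{Dennis--Stein symbol} $\ds rs$ is a central element of $\St_3(O)$ with trivial image in $E_3(O)$. If $rs=0$, it equals $x_{21}(-s)x_{12}(-r)x_{21}(s)x_{12}(r)$. Whenever the symbols are defined, they satisfy
\begin{align}
\ds rs&=\ds sr^{-1},\label{D1}\tag{D1}\\
\ds rs\ds rt&=\ds r{s+t-rst},\label{D2}\tag{D2}\\
\ds r{st}&=\ds{rs}t\ds{rt}s.\label{D3}\tag{D3}
\end{align}
See \cite{DS,KMS}. We use the sign convention of \cite[III.5.11]{We}.
\item[(c)] Let $\mathfrak n$ be a nilpotent ideal such that $O\to O/\mathfrak n$ splits as a ring map. Then the kernel of $K_2(O)\to K_2(O/\mathfrak n)$ is the abelian group generated by the symbols $\ds rs$ with $r$ or $s$ in $\mathfrak n$, subject to the relations \eqref{D1}--\eqref{D3} among these generators \cite{MS}; see also \cite[III.5.11.1]{We}.
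\end{enumerate}

Put $f_e=x_0^eF(c)\in P$. Since $yc\in K$, we have $f_ey\in I$. Let
\[
\sigma_e:=\ds{f_e}y\in\St_3(A).
\]

\begin{proposition}
\label{pro-symbol}
\begin{enumerate}
\item[(1)] If $e\in D$, then $\sigma_e=1$ in $\St_3(A)$.
\item[(2)] If $e\notin D$, then no positive power of $\sigma_e$ lies in the image of $K_2(k)$ in $K_2(A_k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We write the group generated by the symbols additively. By \eqref{D1} and \eqref{D2},
\begin{equation}
\label{E1.4.1}\tag{E1.4.1}
\ds r{s+t}=\ds rs+\ds rt\quad\text{and}\quad\ds{s+t}r=\ds sr+\ds tr\qquad\text{if }rst=0.
\end{equation}
In particular, a symbol with a zero entry vanishes.

Let $U$ be the image of $F(S^l)$ in $A$. Then $U\subseteq N^2$ and $NU=0$. For $u\in U$ and $s,t\in N$, relation \eqref{D3} gives $\ds u{st}=0$. By \eqref{E1.4.1}, $\ds u{u'}=0$ for all $u,u'\in U$. Hence, for $u\in U$ and $s,t\in S$,
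\[
\ds us+\ds ut=\ds u{s+t-ust}=\ds u{s+t}+\ds u{-ust}=\ds u{s+t}.
\]
The symbol $\ds us$ is also additive in $u$, by \eqref{E1.4.1}. As an abelian group, $(\Omega^1_S)^l$ is generated by the expressions $v\,ds$, subject to biadditivity and to $v\,d(st)=sv\,dt+tv\,ds$. So by \eqref{D3} there is a homomorphism
\[
\rho:(\Omega^1_S)^l\to\St_3(A),\qquad v\,ds\mapsto\ds{F(v)}s.
\]
It kills $K\Omega$, and $\rho(\omega_e)=\sigma_e$.

By Lemma \ref{lem-system}, it remains to show that $\rho$ kills $d(S^l)$, that is, $\ds s{F_j}=0$ for $s\in S$. Write $a=a_j$ and $b=b_j$. Since $N^3N^3=0$, we may apply \eqref{E1.4.1} in the first and last steps below. The middle step is a repeated use of \eqref{D3}:
\begin{align*}
\ds s{F_j}&=\ds s{a^2b^2}+\ds s{a^5}+\ds s{b^5}\\
&=2\ds{sab^2}a+2\ds{sa^2b}b+5\ds{sa^4}a+5\ds{sb^4}b\\
&=\ds{s\,\partial F_j/\partial a}a+\ds{s\,\partial F_j/\partial b}b.
\end{align*}
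Both partial derivatives are zero in $A$.

(2) For $r,s\in A_k$, at least one of which lies in $N_k$, put
\[
\mu\ds rs=\sum_{i\geq1}\frac1i\,r^is^{i-1}\,ds\ \in\ \Omega^1_{A_k}/dA_k.
\]
The sum is finite. This assignment respects \eqref{D3} term by term. It respects \eqref{D1} because $\mu\ds rs+\mu\ds sr$ is the differential of $\sum_i(rs)^i/i^2$. Consequently $\mu\ds rs=r^{-1}\log(1-rs)\,dr$, where the coefficient stands for the series $-\sum_ir^{i-1}s^i/i$. So $\mu$ respects \eqref{D2}, since $(1-rs)(1-rt)=1-r(s+t-rst)$. By (c), $\mu$ defines a homomorphism on the kernel of $K_2(A_k)\to K_2(S_k)$.

The symbol $\sigma_e$ lies in this kernel, which meets the image of $K_2(S_k)$ trivially. So if $\sigma_e^n$ comes from $K_2(k)$ for some $n\geq1$, then $\sigma_e^n=1$. Since $f_e^2=0$ in $A$, Lemma \ref{lem-forms} gives
\[
0=\Lambda\mu(\sigma_e^n)=n\Lambda(f_e\,dy)=n\omega_e\quad\text{in }H_k.
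\]
By Lemma \ref{lem-system}, $e\in D$.
\end{proof}

Next we turn symbols into modules by gluing twice. Let
\[
B=\{(f,f')\in P\times P\mid f-f'\in I\}.
\]
This ring is generated by the diagonal copy of $P$ and the pairs $(f,0)$, where $f$ runs over a finite generating set of $I$. Fix a surjection $Q\to B$ from a polynomial ring in finitely many variables over $\Z$. We denote it by a bar, and its kernel by $J$. With a new variable $\tau$, define
\[
C=\{v\in Q[\tau]\mid \bar v(1)=\bar v(0)\}.
\]
The ring $C$ is finitely generated, since it is generated over $Q$ by $\tau J$, $\tau(\tau-1)$ and $\tau^2(\tau-1)$. For $g\in GL_r(B)$, define a $C$-module
\[
L(g)=\{v\in Q[\tau]^r\mid\bar v(1)=g\,\bar v(0)\}.
\]
By flatness, the same formulas describe $B_k$, $C_k$ and $L(g)_k$.

\begin{lemma}
\label{lem-glue}
Let $g\in GL_r(B)$.
\begin{enumerate}
\item[(1)] If $g\in E_r(B)$, then $L(g)\cong C^r$.
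\item[(2)] There is an idempotent $\pi\in M_{2r}(C)$ with $L(g)\cong\pi C^{2r}$. It can be computed from lifts to $Q$ of the entries of $g$ and $g^{-1}$. The natural map $L(g)\otimes_CQ[\tau]\to Q[\tau]^r$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $g$ as a product of matrices $E_{ij}(\bar u)$ with $u\in Q$, and let $\gamma$ be the corresponding product of the matrices $E_{ij}(\tau u)$. Then $\gamma(0)=1$ and $\bar\gamma(1)=g$. So multiplication by $\gamma$ maps $C^r$ isomorphically onto $L(g)$.

(2) Whitehead's identity
\[
\begin{pmatrix}g&0\\0&g^{-1}\end{pmatrix}=
\begin{pmatrix}1&g\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-g^{-1}&1\end{pmatrix}
\begin{pmatrix}1&g\\0&1\end{pmatrix}
\begin{pmatrix}0&-1\\1&0\end{pmatrix}
\]
gives an explicit factorization of the left-hand side into elementary matrices. As in part (1), we obtain $G\in E_{2r}(Q[\tau])$ with $G(0)=1$ and $\bar G(1)=\diag(g,g^{-1})$. Then $\pi=G^{-1}\diag(1_r,0)G$ has entries in $C$. The isomorphism $Q[\tau]^r\to\pi Q[\tau]^{2r}$ given by $v\mapsto G^{-1}(v,0)$ carries $L(g)$ onto $\pi Q[\tau]^{2r}\cap C^{2r}=\pi C^{2r}$. All assertions follow.
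\end{proof}

Call $\xi\in\St_3(P)$ \emph{admissible} if its matrix $w\in E_3(P)$ is congruent to $1$ modulo $I$. In this case put $g_\xi=(w,1)\in SL_3(B)$, and let $\delta(\xi)$ be the image of $\xi$ in $K_2(A_k)$. The element $\delta(\xi)$ is our substitute for the discriminant, and part (2) below is the analogue of \cite[Lemma 3.1]{CPWZ}.

\begin{lemma}
\label{lem-disc}
Let $\xi$ and $\xi'$ be admissible.
\begin{enumerate}
\item[(1)] If $\xi$ has trivial image in $\St_3(A)$, then $g_\xi\in E_3(B)$.
\item[(2)] Suppose that $L(g_\xi)_k^n\oplus C_k^j\cong L(g_{\xi'})_k^n\oplus C_k^j$ for some $n\geq1$ and $j\geq0$. Then $\delta(\xi)^n=\kappa\,\delta(\xi')^n$ for some $\kappa$ in the image of $K_2(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the presentation of the Steinberg group, the kernel of $\St_3(P)\to\St_3(A)$ is normally generated by the $x_{ij}(f)$ with $f\in I$. So $g_\xi$ is a product of elements $(u,u)(E_{ij}(f),1)(u,u)^{-1}$ with $u\in E_3(P)$ and $f\in I$. These lie in $E_3(B)$.

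(2) The two modules are $L(h)_k$ and $L(h')_k$, where $h=g_\xi^{\oplus n}\oplus1_j$ and $h'=g_{\xi'}^{\oplus n}\oplus1_j$. Put $r=3n+j$. By Lemma \ref{lem-glue}(2), the isomorphism is the restriction of some $\gamma\in GL_r(Q_k[\tau])$. Linear interpolation in $\tau$ shows that every vector of $B_k^r$ has the form $\bar v(0)$ with $v\in L(h)_k$. Therefore
\[
\bar\gamma(1)\,h=h'\,\bar\gamma(0).
\]
By (a), the class of $\gamma$ in $K_1(Q_k[\tau])$ is a constant. So $\bar\gamma(0)$ and $\bar\gamma(1)$ have the same class in $K_1(B_k)$, and hence so do $h$ and $h'$. This means that $(g_\xi g_{\xi'}^{-1})^n\in E(B_k)$.

Lift this matrix to $\St(B_k)$, and let $\eta_1,\eta_2\in\St(P_k)$ be the images of the lift under the two projections. The elements $\eta_2$ and $\eta_1^{-1}(\xi\xi'^{-1})^n$ have trivial matrices, so they lie in $K_2(P_k)$, which is $K_2(k)$ by (a). Since $\eta_1$ and $\eta_2$ have the same image in $\St(A_k)$, the image of $(\xi\xi'^{-1})^n$ in $\St(A_k)$ comes from $K_2(k)$.
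\end{proof}

We apply this to the commutator
\[
\xi_e=x_{21}(-y)\,x_{12}(-f_e)\,x_{21}(y)\,x_{12}(f_e).
\]
Its matrix is the direct sum of $(1)$ and
\begin{equation}
\label{E1.6.1}\tag{E1.6.1}
\begin{pmatrix}1-f_ey&-f_e^2y\\ f_ey^2&1+f_ey+f_e^2y^2\end{pmatrix}.
\end{equation}
Since $f_ey\in I$, the element $\xi_e$ is admissible, and by (b) its image in $\St_3(A)$ is $\sigma_e$. Put $g_e=g_{\xi_e}$ and $L_e=L(g_e)$. Then $L_e$ is a projective $C$-module of rank three.

\begin{theorem}
\label{thm-main}
For $e\in\N$, the following are equivalent.
\begin{enumerate}
\item[(1)] $e\in D$.
\item[(2)] $L_e\cong C^3$.
\item[(3)] For some $n\geq1$, the $C_k$-module $(L_e)_k^n$ is generated by $3n$ elements.
\item[(4)] For some $n\geq1$, the $C_k$-module $(L_e)_k^n$ is stably free.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition \ref{pro-symbol}(1) and Lemmas \ref{lem-disc}(1) and \ref{lem-glue}(1) show that (1) implies (2). Clearly (2) implies (3). A surjection from $C_k^{3n}$ onto a projective module of rank $3n$ is an isomorphism, so (3) implies (4). If (4) holds, then Lemma \ref{lem-disc}(2), with $\xi=\xi_e$ and $\xi'=1$, shows that $\sigma_e^n$ comes from $K_2(k)$. So $e\in D$ by Proposition \ref{pro-symbol}(2).
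\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The rings above do not depend on $e$, so we may fix presentations for them once and for all. Fix also a surjection $R=\Z[t_1,\dots,t_m]\to C$ and generators $c_1,\dots,c_s$ of its kernel. By adding variables, we may assume that $m\geq3$ and that $t_m$ maps to zero.

By \eqref{E1.6.1}, the entries of $g_e^{\pm1}$ are explicit polynomials in $(yF(c),0)\in B$ with coefficients in $P$. By Lemma \ref{lem-glue}(2), we can therefore compute from $e$ an idempotent $\pi_e\in M_6(C)$ whose image is isomorphic to $L_e$. Since $D$ is not recursive, part (2) follows from Theorem \ref{thm-main}.

We can also compute a lift $\tilde\pi_e\in M_6(R)$ of $\pi_e$. The matrix
\[
\Phi_e=\big(\,1-\tilde\pi_e\ \big|\ c_11_6\ \big|\ \cdots\ \big|\ c_s1_6\,\big)
\]
presents $L_e$ as an $R$-module. Two $C_k$-modules are isomorphic over $R_k$ exactly when they are isomorphic over $C_k$, and $L_0$ is free over $C$ because $0\in D$. So $(\coker\Phi_e)_k\cong(\coker\Phi_0)_k$ if and only if $e\in D$. This proves part (1).
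\end{proof}

\section{Proof of Theorem \ref{thm2}}
\label{sec2}

We keep $R$ and $\Phi_e$ as above. The first lemma goes back to Fitting.

\begin{lemma}
\label{lem-fitting}
Let $\Phi$ and $\Phi'$ be $a\times b$ matrices over $R$ with isomorphic cokernels. Form the $2a\times2(a+b)$ matrices
\[
\Psi=\begin{pmatrix}\Phi&0&0\\0&1_a&0\end{pmatrix},\qquad
\Psi'=\begin{pmatrix}\Phi'&0&0\\0&1_a&0\end{pmatrix}.
\]
Then $U\Psi=\Psi'V$ for some invertible matrices $U$ and $V$ over $R$.
\end{lemma}

\begin{proof}
Let $\beta,\beta':R^a\to L$ be the two surjections onto the common cokernel. Each factors through the other. So the maps $(\beta,0)$, $(\beta,\beta')$, $(0,\beta')$ and $(\beta',0)$ from $R^{2a}$ to $L$ differ by automorphisms of $R^{2a}$. Comparing kernels, we find an invertible $U$ such that $X=U\diag(\Phi,1_a)$ and $X'=\diag(\Phi',1_a)$ have the same column span. Column operations take $(X\mid0)$ to $(X\mid X')$, then to $(0\mid X')$, and then to $(X'\mid0)$.
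\end{proof}

Let $\Psi_e$ be obtained from $\Phi_e$ as in the lemma. It has $12$ rows and its cokernel is $L_e$. Define the square matrix
\[
Z_e=\begin{pmatrix}0&\Psi_e\\0&0\end{pmatrix},
\]
with square diagonal blocks, and let $n$ be its size. Note that $Z_e^2=0$.

\begin{lemma}
\label{lem-nilp}
\begin{enumerate}
\item[(1)] If $e\in D$, then $Z_e$ is conjugate to $Z_0$ under $SL_n(R)$.
\item[(2)] Let $\gamma:R_k^n\to R_k^n$ be a bijection that is semilinear with respect to a $k$-algebra automorphism of $R_k$. If $\gamma Z_e=Z_0\gamma$, then $e\in D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Theorem \ref{thm-main} and Lemma \ref{lem-fitting}, a matrix $\diag(U,V)$ conjugates $Z_e$ to $Z_0$. Its determinant is $\pm1$. The last row and column of $Z_0$ vanish, so the sign can be corrected by $\diag(1,\dots,1,-1)$.

(2) We have $\coker Z_e\cong L_e\oplus R^{n-12}$ and $t_mL_e=0$. So $(L_e)_k$ is the torsion submodule of $(\coker Z_e)_k$, and $\gamma$ induces a semilinear bijection $(L_e)_k\to(L_0)_k$. Hence $(L_e)_k$ is generated by three elements, and Theorem \ref{thm-main} applies.
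\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(1) By Lemma \ref{lem-nilp}, the matrices $1+Z_e$ and $1+Z_0$ are conjugate in either group if and only if $e\in D$.

(2) Regard $R[v_1,\dots,v_n]$ as the symmetric algebra of $R^n$, and let $\varphi_e$ be the automorphism induced by the invertible matrix $Z_e-1$. If $e\in D$, then $\varphi_e$ and $\varphi_0$ are conjugate by Lemma \ref{lem-nilp}(1).

Conversely, suppose that $\psi\varphi_e=\varphi_0\psi$ for a $k$-algebra automorphism $\psi$ of $R_k[v_1,\dots,v_n]$. For every $e$, the matrix $Z_e-2$ is invertible over $R_k$, so the elements $\varphi_e(f)-f$ generate the ideal $\mathfrak v=(v_1,\dots,v_n)$. Thus $\psi(\mathfrak v)=\mathfrak v$. So $\psi$ induces an automorphism of $R_k$, and a semilinear bijection of $\mathfrak v/\mathfrak v^2=R_k^n$ that intertwines $Z_e$ and $Z_0$. By Lemma \ref{lem-nilp}(2), $e\in D$.
\end{proof}

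\section{Proof of Theorem \ref{thm3}}
\label{sec3}

We use two classical theorems. The Whitehead group of $\Z^m$ is trivial \cite{BHS}, so homotopy equivalences of finite complexes with this fundamental group are simple. Simple homotopy equivalent compact polyhedra of dimension at most $m$ in $\mathbb R^{2m+5}$ have PL homeomorphic regular neighborhoods \cite{Wh}.

Let $R'=\Z[\zeta_1^{\pm1},\dots,\zeta_m^{\pm1}]$ be the group ring of $\Z^m$. The substitution $t_i=\zeta_i+\zeta_i^{-1}$ makes $R'$ a free $R$-module of rank $2^m$. Let $Y$ be the wedge of the $m$-torus with twelve $2$-spheres, so that $\pi_2(Y)=(R')^{12}$. Attach one $3$-cell to $Y$ along each column of $\Psi_e$, and call the result $X_e$. Then
\begin{equation}
\label{E3.0.1}\tag{E3.0.1}
\pi_1(X_e)=\Z^m,\qquad\pi_2(X_e)=L_e\otimes_RR'.
\end{equation}

\begin{lemma}
\label{lem-complex}
If $e\in D$, then $X_e$ is homotopy equivalent to $X_0$.
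\end{lemma}

\begin{proof}
Choose invertible $U$ and $V$ with $U\Psi_e=\Psi_0V$. There is a map $Y\to Y$ that is the identity on the torus and induces $U$ on $\pi_2$. The $R'$-module $\pi_3(X_0,Y)$ is free on the attached cells, and its boundary map is $\Psi_0$. So the columns of $V$ provide an extension $X_e\to X_0$. On universal covers, this map induces $U$ on $H_2(\tilde Y)$ and $V$ on the relative groups $H_3(\tilde X_e,\tilde Y)$. It is therefore a homology isomorphism of universal covers. Since it is also an isomorphism on $\pi_1$, it is a homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Using simplicial mapping cones, we can construct from $\Psi_e$ a finite $m$-dimensional simplicial complex homotopy equivalent to $X_e$. Embed it linearly in $\mathbb R^{2m+5}$, and let $M_e$ be the boundary of a second derived neighborhood. This is a closed PL manifold of dimension $2m+4$, computable from $e$. By general position, $\pi_1(M_e)$ and the module $\pi_2(M_e)$ are given by \eqref{E3.0.1}.

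If $e\in D$, then $M_e$ is PL homeomorphic to $M_0$, by Lemma \ref{lem-complex} and the two theorems quoted above. Conversely, a homotopy equivalence $M_e\to M_0$ induces a semilinear bijection $L_e\otimes_RR'\to L_0\otimes_RR'$. So $L_e\otimes_RR'$ is generated by three elements over $R'$. Restricting scalars to $R$, we see that $L_e^{2^m}$ is generated by $3\cdot2^m$ elements. By Theorem \ref{thm-main}, $e\in D$.
\end{proof}

\section{Examples and Questions}
\label{sec4}

We record three further consequences of Theorem \ref{thm-main}, and then some cases that our method does not reach.

\begin{example}
(1) Regard $(L_e)_k$ as an $R_k$-module. Locally it is isomorphic to $C_k^3$, so its Fitting ideals and localizations do not depend on $e$. However, it is generated by three elements if and only if $e\in D$. Hence the minimal number of generators of a module over $k[t_1,\dots,t_m]$ is not computable.

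(2) The class $[L_e]-3[C]\in K_0(C)$ is zero if $e\in D$, and has infinite order otherwise. So equality in $K_0$ of a fixed finitely generated domain can be undecidable.

(3) The matrix $g_e\in SL_3(B)$ is a product of elementary matrices if and only if $e\in D$. So membership in $E_3(B)$ is undecidable.
\end{example}

Our value of $m$ is large, and we have not tried to reduce it.

\begin{question}
What is the least $m$ for which isomorphism of finitely generated $\Q[t_1,\dots,t_m]$-modules is undecidable? Is the problem decidable over $\Z[t]$?
\end{question}

The ring $C$ is not normal. By \eqref{E1.6.1}, $L_e$ is the direct sum of $C$ and a module of rank two, so stable freeness is already undecidable in rank two.

\begin{question}
Is freeness decidable for projective modules of rank two? Is it decidable for projective modules over smooth affine $\overline{\Q}$-algebras?
\end{question}

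In positive characteristic, the Euler operators see exponents only modulo the characteristic, and Lemma \ref{lem-euler} fails.

\begin{question}
Is isomorphism of finitely generated modules decidable for polynomial rings over a finite field?
\end{question}

\end{document}
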